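\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}

\begin{document}
\title{Sections of rationally connected fibrations\\ over Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle \setcounter{section}{-1}

\begin{abstract}
Let $f:X\rightarrow S$ be a proper holomorphic map of complex manifolds whose general fibers are projective and rationally connected. We study its holomorphic sections when $S$ is a Stein manifold of arbitrary dimension. If $f$ is smooth, we prove that they satisfy the Oka principle, without any assumption of local triviality or rationality. In particular, a section exists if $S$ is contractible or is a surface. When there are singular fibers, we show that a holomorphic section given over the discriminant locus extends holomorphically to $S$ if and only if it extends to a continuous section of the smooth locus of $f$.
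\end{abstract}

\section{Introduction}
The basic existence result for sections of rationally connected fibrations is due to Graber, Harris and Starr:

\begin{theo}\label{ghs} (\cite{GHS}) A proper morphism from a complex variety onto a smooth curve, with rationally connected general fiber, has a section.
\end{theo}

This fails over a base of dimension $2$. For example, for $d\geq2$ the smooth family of Fano hypersurfaces
\begin{equation}\label{tsen}
\sum_{0\leq i,j<d}x^iy^j\,T_{ij}^d=0,\qquad (x,y)\in(\C^*)^2,
\end{equation}
has no rational section. The positive results of de Jong, He and Starr \cite{dJHS} over surfaces require rational simple connectedness of the fibers, a much stronger condition.

For holomorphic sections over a Stein base, one can hope that the only obstructions are topological. This is the Oka principle. It holds for locally trivial bundles with homogeneous fibers by the work of Grauert, and for submersions having local fiber-dominating sprays by the work of Gromov \cite{gromov} (see \cite[Chapters 5 and 6]{F}). The precise property is recalled in Definition \ref{defoka}. We are thus led to the following analytic form of the Graber--Harris--Starr problem in higher dimension.

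\begin{question}\label{q1} Let $f:X\rightarrow S$ be a smooth proper family of rationally connected projective manifolds over a Stein manifold. Is every continuous section of $f$ homotopic to a holomorphic one? For instance, does $f$ have a holomorphic section if $S$ is a ball?
\end{question}

Earlier work is of two kinds. The first concerns one-dimensional bases. Campana and Winkelmann \cite{CW} constructed dense entire curves in rationally connected manifolds. Benoist and Wittenberg \cite{BW} studied the approximation of holomorphic sections over curves. The one-dimensional version of the Oka principle, called Oka-1 by Alarc\'on and Forstneri\v{c} \cite{AF}, is treated for smooth projective morphis with rationally connected fibers in \cite{oka1}. The second kind allows any Stein base, but concerns locally trivial families of special varieties. For example, smooth projective retract rational varieties are elliptic in the sense of Gromov, by Banecki \cite{banecki}. This approach produces algebraic sprays, and so it applies only to unirational fibers.

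Our first result answers Question \ref{q1}.

\begin{theo}\label{main1} Let $f:X\rightarrow B$ be a proper holomorphic submersion of complex manifolds whose fibers are projective and rationally connected. Then $f$ has the Oka property. In particular, if $B$ is Stein, the inclusion of the space of holomorphic sections of $f$ in the space of continuous sections is a weak homotopy equivalence.
\end{theo}

\begin{rema}{\rm When $B$ is a point, the Oka property concerns maps from Stein spaces to the fiber, and the theorem says that the fiber is an Oka manifold. The statement for families is not a formal consequence of this case. Our construction of sprays works only over a dense open subset of the parameter space (see Remark \ref{whygeneric}), and the special fibers need a second argument.}
\end{rema}

Theorem \ref{ghs} allows arbitrary singular fibers, and so does our main result. Let $f:X\rightarrow S$ be a proper holomorphic map of complex manifolds, with $S$ Stein. Let $\Delta\subset S$ be a closed analytic subset outside of which $f$ is a submersion with rationally connected projective fibers. Denote by $X^\circ\subset X$ the open set where $f$ is a submersion. Any holomorphic section of $f$ takes its values in $X^\circ$.

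\begin{theo}\label{main2} Let $K\subset S$ be a compact $\OO(S)$-convex set. Let $s:S\rightarrow X^\circ$ be a continuous section which is holomorphic near $K$ and whose restriction to $\Delta$ is holomorphic. Then $s$ is homotopic, through sections equal to $s$ on $\Delta$ and arbitrarily close to $s$ on $K$, to a holomorphic section.
\end{theo}

In low dimension the topological condition is automatic, and we get existence theorems of the same shape as Theorem \ref{ghs}.

\begin{coro}\label{existence} (i) If $\Delta=\emptyset$, and $S$ is contractible or has dimension $\leq2$, then $f$ has a holomorphic section.

(ii) If $\dim S=2$, every holomorphic section $\Delta\rightarrow X^\circ$ extends to a holomorphic section of $f$.
\end{coro}

\begin{rema}{\rm Thus any family of smooth hypersurfaces of degree $\leq N$ in $\PP^N$, parameterized by a ball or by a Stein surface, has a holomorphic section. Example (\ref{tsen}) shows that these sections are in general transcendental. We obtain no statement on rational sections or on unirationality.}
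\end{rema}

The sprays are obtained by smoothing combs with conjugate teeth, an idea introduced by Koll\'ar \cite{Klocal} over local fields. In a family, the teeth degenerate and collide. We make the smoothing parameter vanish where this happens, which creates indeterminacies in codimension $2$. We then use other teeth to move these indeterminacies away from a given point. On the analytic side, we rely on the gluing and stratification methods of Forstneri\v{c} \cite{F}, \cite{Fstrat}, and on the work of Kusakabe \cite{Ku1}, \cite{Ku2}.

The plan is the following. Section \ref{secprel} reduces the Oka property to the existence of enough sprays with one parameter. Section \ref{secgen} constructs such sprays over a dense Zariski open subset of the base of an algebraic family. Section \ref{secspec} deals with the special and singular fibers, and contains the proofs of the results stated above.

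\section{Preliminaries on sprays and the Oka property}\label{secprel}

Complex spaces are reduced, and distances are measured with a complete metric. We write $\BB$ for an open ball centered at $0$. Let $\pi:Y\rightarrow B$ be a holomorphic submersion of relative dimension $n$, with vertical tangent bundle $T_\pi$.

\begin{Defi}\label{defoka}{\rm The map $\pi$ has the {\it Oka property} if the following holds. Let $S$ be a Stein space, $S'\subset S$ a closed analytic subset, $K\subset S$ a compact $\OO(S)$-convex set, and $p:S\rightarrow B$ a holomorphic map. Let $s:S\rightarrow Y$ be a continuous lift of $p$ which is holomorphic near $K$ and on $S'$. Then $s$ is homotopic to a holomorphic lift, through lifts which are equal to $s$ on $S'$, holomorphic near $K$, and arbitrarily close to $s$ on $K$. One requires the same for compact families of such data (see \cite[Section 7.4]{F}).}
\end{Defi}

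This property is stable under base change. If $g:\Omega\rightarrow Y$ is holomorphic, a {\it spray over $g$} is a holomorphic map $\sigma:\Omega\times\C^k\rightarrow Y$ such that
$$\sigma(\zeta,0)=g(\zeta),\qquad \pi(\sigma(\zeta,y))=\pi(g(\zeta)).$$
It is {\it dominating} if $\partial_y\sigma(\zeta,0)$ maps onto $T_{\pi,g(\zeta)}$ for all $\zeta$.

\begin{theo}\label{kusakabe} (\cite[Theorem 1.3]{Ku2}) Assume that $B$ is covered by open sets $U$ with the following property. For any compact convex $K\subset\C^m$ and any holomorphic map $g$ from a neighborhood of $K$ to $\pi^{-1}(U)$, there is a dominating spray over $g$ near $K$. Then $\pi$ has the Oka property.
\end{theo}

We also use two local results on sections.

\begin{prop}\label{local} (\cite[Proposition 3.3.2 and Theorem 3.4.1]{F}) Let $\pi:Y\rightarrow S$ be a holomorphic submersion onto a Stein space.

(a) The image of a holomorphic section $s$ has a neighborhood which is isomorphic over $S$ to a neighborhood of the zero section of $s^*T_\pi$.

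(b) Let $K$ be compact and $\OO(S)$-convex, let $\Delta\subset S$ be closed analytic, and let $s$ be a section which is holomorphic near $K$ and on $\Delta$. Then there are holomorphic sections defined near $K\cup\Delta$, equal to $s$ on $\Delta$ and arbitrarily close to $s$ on $K$.
\end{prop}

Holomorphic vector bundles on convex domains are trivial. Hence, by (a), a holomorphic map $g$ to $Y$ defined near a compact convex set $K$ admits a {\it chart}. By this we mean a holomorphic map $G$, defined near $K\times\overline\BB\subset\C^m\times\C^n$, such that $G(\zeta,0)=g(\zeta)$ and $G(\zeta,\cdot)$ is an open embedding into the fiber of $\pi$ through $g(\zeta)$.

All our gluings rest on the following simple form of the splitting lemma of \cite[Section 5.9]{F}. Let $U_0,U_1\subset\C$ be open sets whose intersection $U_{01}$ is bounded. Assume that some smooth function $\chi$ on $\C$ is equal to $1$ near $U_0\setminus U_1$ and to $0$ near $U_1\setminus U_0$. For a bounded holomorphic function $u$ on $U_{01}$, let $\mathcal Cu$ be the Cauchy--Green transform of $u\overline\partial\chi$ over $U_{01}$, and put
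$$J_0u=(1-\chi)u+\mathcal Cu,\qquad J_1u=\chi u-\mathcal Cu.$$
These are bounded operators $J_i:H^\infty(U_{01})\rightarrow H^\infty(U_i)$ with $J_0u+J_1u=u$. If $U_1$ is a neighborhood of $\infty$ and $U_0$ is bounded, then $J_1u$ vanishes at $\infty$.

\begin{lemm}\label{split} Let $c:U_{01}\times\BB\rightarrow\C^n$, $\BB\subset\C^n$, be holomorphic with sufficiently small supremum norm $\|c\|$. There exist $\alpha\in H^\infty(U_0)^n$ and $\beta\in H^\infty(U_1)^n$ such that
$$\alpha(w)+c(w,\alpha(w))=\beta(w)\quad{\rm on}\ U_{01},$$
$$\alpha=-J_0c(\cdot,0)+O(\|c\|^2),\qquad\beta=J_1c(\cdot,0)+O(\|c\|^2).$$
If $c$ depends holomorphically on parameters, so do $\alpha$ and $\beta$.
\end{lemm}
{\bf Proof.} By the Cauchy estimates, $\alpha\mapsto-J_0c(\cdot,\alpha)$ is a contraction, with ratio $O(\|c\|)$, of a fixed small closed ball in $H^\infty(U_0)^n$. Let $\alpha$ be its fixed point and put $\beta=J_1c(\cdot,\alpha)$. The iterates converge uniformly, which gives the holomorphic dependence on parameters.
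\cqfd

Let now $\pi:Y\rightarrow B$ be a submersion of complex manifolds, and consider the following condition.

\medskip
(P) {\it For any holomorphic map $g$ to $Y$ defined near a compact convex set $K\subset\C^m$, and any $\zeta_0\in K$, the space $T_{\pi,g(\zeta_0)}$ is spanned by the vectors $\partial_y\sigma(\zeta_0,0)$, where $\sigma$ runs over the sprays over $g$ near $K$ with one parameter $y\in\C$.}

\begin{prop}\label{criterion} If $B$ is covered by open sets over which $\pi$ satisfies {\rm (P)}, then $\pi$ has the Oka property.
\end{prop}
{\bf Proof.} We check the hypothesis of Theorem \ref{kusakabe}, so we may assume that $\pi$ satisfies (P). The main step is the following lemma. The Runge cut-off function in its proof is borrowed from \cite{Ku1}. Fix a compact interval $I$ and put $Q_t=[a,t]+iI\subset\C$.

\begin{lemm}\label{runge} Let $D\subset\C^m$ be compact and convex, and let $a<b<b'$. Let $\phi$ be a holomorphic map to $Y$, defined near $D\times Q_b$, such that $\pi(\phi(z,w))=p(z)$ does not depend on $w$. Then $\phi$ is a uniform limit on $D\times Q_b$ of holomorphic lifts of $p$ defined near $D\times Q_{b'}$.
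\end{lemm}
{\bf Proof.} Choose $b<b_1<b'$ such that $\phi$ is defined near $L:=D\times Q_{b_1}$, and write $\zeta=(z,w)$. Let $\mathcal H$ be the set of holomorphic lifts of $p$ defined near $L$, with the topology of uniform convergence on $L$.

We call $g\in\mathcal H$ {\it extendable} if, for all $t\in(a,b_1)$ and $\epsilon>0$, there is a holomorphic lift $F(\zeta,\tau)$ of $p$, defined near $D\times Q_{b'}\times\{0\}\subset\C^{m+1}\times\C^n$, such that on $D\times Q_t$ the map $F(\cdot,0)$ is $\epsilon$-close to $g$ and $\partial_\tau F(\cdot,0)$ is an isomorphism onto $T_\pi$. A map independent of $w$ is extendable, since we can take a chart for $F$. Contracting $Q_{b_1}$ linearly to a point joins $\phi$ to such a map by a path in $\mathcal H$. It therefore suffices to prove that extendability is a locally constant condition on $\mathcal H$.

Let $g\in\mathcal H$, and let $G$ be a chart of $g$. By (P) and compactness, there are one-parameter sprays $\sigma_1,\ldots,\sigma_k$ over $G$ near $L\times\overline\BB$ whose derivatives span $T_\pi$ along $L\times\{0\}$. For small $\tau$ and $y$, write
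$$\sigma_i(\zeta,\tau,y)=G(\zeta,\theta_i(\zeta,\tau,y)),\qquad\theta_i(\zeta,\tau,0)=\tau.$$
Let $\Theta(\zeta,\cdot,y_1,\ldots,y_k)$ be the composition of the maps $\theta_i(\zeta,\cdot,y_i)$. The matrix $\partial_y\Theta(\zeta,0,0)$ is surjective, so it has a holomorphic right inverse near $L$. By the implicit function theorem, any two holomorphic functions $\tau(\zeta),\tau'(\zeta)$ which are small on $L$ satisfy $\tau'=\Theta(\zeta,\tau,y(\zeta))$ for some small holomorphic $y(\zeta)$. We are thus reduced to the following assertion, in which $\sigma$ is one of the $\sigma_i$ and the functions $\tau_0(\zeta)$, $y(\zeta)$ are small:
$$g_0=G(\zeta,\tau_0(\zeta))\ \hbox{extendable}\quad\Longrightarrow\quad g_1=\sigma(\zeta,\tau_0(\zeta),y(\zeta))\ \hbox{extendable}.$$

Choose $t<t_1<t_2<b_1$, and let $F$ approximate $g_0$ on $D\times Q_{t_2}$ as in the definition. Near $D\times Q_{t_2}\times\{0\}$ we have $F(\zeta,\tau)=G(\zeta,u(\zeta,\tau))$, where $u(\cdot,0)$ is close to $\tau_0$ and $\partial_\tau u$ is invertible. Fix a neighborhood $D_1$ of $D$, a ball $\BB_1$ and an open rectangle $U\supset Q_{b'}$, and put
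$$U_0=U\cap\{{\rm Re}\,w<t_2\},\qquad U_1=U\cap\{{\rm Re}\,w>t_1\}.$$
We take these sets so small that $F$ is defined near the closure of $D_1\times U\times\BB_1$, and that $u$ and $y$ are defined near the closure of $D_1\times U_0\times\BB_1$, with $u(\zeta,\cdot)$ an embedding.

By Runge's theorem, there are polynomials $\chi_\nu(w)$ tending uniformly to $1$ near $Q_t$ and to $0$ on $\overline{U}_{01}$. As $\sigma$ is entire in its last variable, the maps
$$F_\nu(\zeta,\tau)=\sigma\big(\zeta,u(\zeta,\tau),\chi_\nu(w)y(\zeta)\big)$$
are all defined on $D_1\times U_0\times\BB_1$. Over $U_{01}$ they converge to $F$. Hence $F_\nu(\zeta,\tau)=F(\zeta,\tau+c_\nu(\zeta,\tau))$ there for $\tau\in\frac12\BB_1$, with $\|c_\nu\|\rightarrow0$. Lemma \ref{split}, with parameters $(z,\tau)\in D_1\times\frac14\BB_1$, gives functions $\alpha_\nu,\beta_\nu$ tending to $0$ such that
$$F_\nu(\zeta,\tau+\alpha_\nu)=F(\zeta,\tau+\beta_\nu)\quad\hbox{for }w\in U_{01}.$$
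The two sides glue to a lift of $p$ on $D_1\times U\times\frac14\BB_1$. Near $D\times Q_t\times\{0\}$, these lifts converge to $\sigma(\zeta,u(\zeta,\tau),y(\zeta))$. At $\tau=0$ this limit is close to $g_1$, and its $\tau$-derivative is invertible because $u$ and $y$ are small. So $g_1$ is extendable.
\cqfd

Let now $g$ be holomorphic near a compact convex set $K$. Choose a chart $G$ of $g$ near $K_1\times Q^n$, where $K_1$ is a compact convex neighborhood of $K$ and $Q\subset\C$ is a small square centered at $0$. Lemma \ref{runge} allows us to move any side of any factor $Q$ arbitrarily far, with an arbitrarily small error on the previous compact set. We do this infinitely many times with summable errors. The limit is a holomorphic lift $\sigma:{\rm int}\,K_1\times\C^n\rightarrow Y$ of $\pi\circ g$ which is close to $G$ on ${\rm int}\,K_1\times Q^n$. By the implicit function theorem, $\sigma(\zeta,\theta(\zeta))=g(\zeta)$ for a small holomorphic function $\theta$. Then $\sigma(\zeta,\theta(\zeta)+y)$ is a dominating spray over $g$.
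\cqfd

\section{On the existence of sprays in a general family}\label{secgen}

In this section, $H$ is a smooth irreducible complex affine variety, and $\XX\subset H\times\PP^N$ is a closed subvariety such that $\pi:\XX\rightarrow H$ is smooth with rationally connected fibers of dimension $n\geq1$.

\begin{theo}\label{generic} There is a dense Zariski open set $H^\circ\subset H$ over which $\pi$ satisfies {\rm (P)}, and hence has the Oka property.
\end{theo}
{\bf Proof.} We introduce the variety
$$W=\Big\{(b,\gamma,\xi)\in H\times\C^{N+1}\times\C^{N+1}:\ \sum_i\gamma_i\xi_i=1,\ [\gamma]\in\XX_b\Big\}.$$
It is affine, and is a fiber bundle over $\XX$ with fiber $\C^*\times\C^N$. Thus $W$ is smooth and irreducible, and $W\rightarrow H$ is smooth with irreducible fibers. We write $b(x)$, $\gamma(x)$ for the coordinates of $x\in W$, and put $R=\C[W][z]$.

A {\it tooth} is a triple $(P,h,r)$ of the following kind:
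\begin{itemize}
\item $P\in R$ is monic in $z$ and irreducible, $h\in R$ is not divisible by $P$, and $\partial_zP$ is invertible on $\Sigma:=\{P=0,\ h\neq0\}\subset W\times\C$;
\item $r:\Sigma\times\PP^1\rightarrow\XX$ is a family of nonconstant free rational curves $r_{x,a}:\PP^1\rightarrow\XX_{b(x)}$, with $r_{x,a}(0)=[\gamma(x)]$.
\end{itemize}
We put $v(x,a)=r'_{x,a}(0)\in T_{\pi,[\gamma(x)]}$.

\begin{lemm}\label{teeth} There is a finite set of teeth such that, for every $x\in W$, their vectors $v(x,a)$, $(x,a)\in\Sigma$, span $T_{\pi,[\gamma(x)]}$.
\end{lemm}
{\bf Proof.} Let $x\in W$. There is a very free rational curve in $\XX_{b(x)}$ through $[\gamma(x)]$ (\cite{KMM}, \cite[IV.3.9]{Kbook}). The tangent vectors of its deformations through this point fill an open subset of the tangent space. Let $r_0$ be one of these very free curves. The $W$-scheme of morphisms from $\PP^1$ to the fibers of $\pi$ sending $0$ to $[\gamma]$ is smooth over $W$ at $r_0$, because $H^1(r_0^*T_\pi(-1))=0$. So $r_0$ extends to a family of free curves over an \'etale neighborhood of $x$.

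This neighborhood can be taken standard \'etale, that is, of the form $\{P=0,\ h\neq0\}$ with $P$ monic and $\partial_zP$ invertible. As $W$ is normal, the monic irreducible factors of $P$ lie in $R$. We replace $P$ by the factor vanishing at the marked point, and multiply $h$ by the other factors. This gives a tooth, and $n$ such teeth span at $x$. The spanning condition is Zariski open on $W$, since \'etale maps are open. We conclude by quasi-compactness.
\cqfd

Fix such a finite set of teeth. For each of them, $\{P=0\}$ is irreducible and finite over $W$, so $\{P=h=0\}$ projects to a proper closed subset of $W$. Let $W'$ be the union of these closed subsets. We define $H^\circ$ to be the image of $W\setminus W'$ in $H$. It is open and dense, and $W'\cap W_b$ is nowhere dense in $W_b$ for $b\in H^\circ$.

The next lemma smooths a tooth, also across the locus where the tooth is not defined. Its proof is given at the end of the section. We denote by $d$ the degree of the curves $r_{x,a}$ in $\PP^N$.

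\begin{lemm}\label{smoothing} Let $(P,h,r)$ be a tooth. There are an integer $\nu$ and a vector $\omega\in h^{\deg P}R^{N+1}$, whose image in $T_{[\gamma]}\PP^N$ is equal to $h^\nu v$ along $\Sigma$, with the following property. For any $\varphi\in\C[z]$, there is a holomorphic map $q(x,z,\epsilon)$ from a neighborhood of $W\times\C\times\{0\}$ in $W\times\C\times\C$ to $\C^{N+1}$ such that:

(i) $q(x,z,\epsilon)$ lies in the affine cone over $\XX_{b(x)}$;

(ii) $q=P^d\gamma+\epsilon\varphi P^{d-1}\omega+O(\epsilon^2)$;

(iii) for $\epsilon\neq0$, $q$ vanishes only where $P=\varphi h=0$.
\end{lemm}

We now prove (P). Let $g$ be a holomorphic map to $\pi^{-1}(H^\circ)$, defined near a compact convex set $K$. After slightly enlarging $K$, it suffices to construct sprays over $\Omega:={\rm int}\,K$ which span at a given point $\zeta_0\in\Omega$. Let $G$ be a chart of $g$. We use it to identify $T_{\pi,g(\zeta_0)}$ with $\C^n$.

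\medskip
{\it Step 1: choice of the teeth.} The map $G$ has a holomorphic lift $\widehat G=(b,\gamma,\xi)$ to $W$ near $K\times\overline\BB$. Indeed, $G^*\OO(1)$ is trivial, which gives $\gamma$, and Cartan's Theorem B gives $\xi$. We may replace $(\gamma,\xi)$ by
$$\big(\lambda\gamma,\ \lambda^{-1}(\xi+\eta-(\eta\cdot\gamma)\xi)\big),\qquad\lambda\in\C^*,\ \eta\in\C^{N+1},$$
and so prescribe the lift arbitrarily at one point. Since $G(\zeta_0,\BB)$ is open in a fiber over $H^\circ$, we can arrange that
\begin{equation}\label{proper}
\{\tau\in\BB:\ \widehat G(\zeta_0,\tau)\in W'\}\ \hbox{is a proper analytic subset of }\BB.
\end{equation}

Put $x_0=\widehat G(\zeta_0,0)$. For a tooth and a polynomial $\varphi$, let $\mu(z)$ be the image of $\varphi(z)\omega(x_0,z)/P(x_0,z)$ in the tangent space of $\PP^N$. By (i) and (ii), it is a rational function of $z$ with values in $T_{\pi,g(\zeta_0)}=\C^n$. It has no pole at the zeros of $h(x_0,\cdot)$, since $h^{\deg P}$ divides $\omega$. Its other poles are simple, and the sum of its residues is
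$$V=\sum_{(x_0,a)\in\Sigma}\frac{\varphi(a)h(x_0,a)^\nu}{\partial_zP(x_0,a)}\,v(x_0,a).$$
We only use polynomials $\varphi$ which have no common root with $P(x_0,\cdot)$. Their values at the roots of $P(x_0,\cdot)$ are arbitrary nonzero numbers. By Lemma \ref{teeth}, we can thus choose $n$ teeth and polynomials whose vectors $V_1,\ldots,V_n$ form a basis of $\C^n$.

We take each of them twice, and get data $P_i,h_i,\varphi_i,q_i,\mu_i,V_i$ for $1\leq i\leq2n$. Let $\mu_i^-$ be the sum of the principal parts of $\mu_i$, so that $\mu_i^-(z)=V_i/z+O(z^{-2})$ at infinity. Choose $\rho$ such that the roots of all the polynomials $P_i(\widehat G(\zeta,\tau),\cdot)$, $(\zeta,\tau)\in K\times\overline\BB$, have modulus $<\rho$. Then choose points $z_i\in\C$ so far apart that the discs $D_i=\{|z-z_i|<\rho+2\}$ have disjoint closures and that
\begin{equation}\label{span}
\hbox{for each }z\in\overline{D}_i,\hbox{ the vectors }\mu_j^-(z-z_j),\ j\neq i,\hbox{ span }\C^n.
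\end{equation}
This is possible because the $V_j$, $j\neq i$, contain a basis.

\medskip
{\it Step 2: gluing on the Riemann sphere.} Put
$$U_0=\bigcup_iD_i,\qquad U_1=\{z:\ |z-z_i|>\rho+1\hbox{ for all }i\}.$$
Let $\epsilon=(\epsilon_1,\ldots,\epsilon_{2n})$ be small, $\zeta\in\Omega$ and $\tau\in\frac12\BB$. On the annulus $D_i\cap U_1$, the function $P_i(\widehat G(\zeta,\tau),z-z_i)$ is bounded away from $0$. By (i) and (ii), we can therefore write on this annulus
$$[q_i(\widehat G(\zeta,\tau),z-z_i,\epsilon_i)]=G\big(\zeta,\tau+c(\zeta,\tau,z,\epsilon)\big).$$
Here $c=O(|\epsilon|)$ uniformly, and $c(\zeta_0,0,z,\epsilon)=\epsilon_i\mu_i(z-z_i)+O(|\epsilon|^2)$.

Lemma \ref{split}, with parameters $(\zeta,\epsilon)$, provides functions $\alpha$ on $U_0$ and $\beta$ on $U_1\cup\{\infty\}$, with $\beta=0$ at $z=\infty$. The formulas
$$\Phi_\epsilon(\zeta,z)=\left\{\begin{array}{ll}G(\zeta,\beta)&\hbox{for }z\in U_1\cup\{\infty\},\\ {}[q_i(\widehat G(\zeta,\alpha),z-z_i,\epsilon_i)]&\hbox{for }z\in D_i\end{array}\right.$$
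agree on $U_{01}$. They define a holomorphic lift of $\pi\circ g$ on $(\Omega\times\PP^1)\setminus E_\epsilon$, where $E_\epsilon$ is the set of points at which the vector $q_i$ in the second formula vanishes. This set is contained in the region where $|z-z_i|\leq\rho+1$ for some $i$, so it is a closed analytic subset of $\Omega\times\PP^1$. We have $\Phi_\epsilon(\zeta,\infty)=g(\zeta)$. At $\zeta=\zeta_0$, the first order terms in Lemma \ref{split} are given by
\begin{equation}\label{firstorder}
\beta=\sum_j\epsilon_j\mu_j^-(z-z_j)+O(|\epsilon|^2),\qquad
\frac{\partial\alpha}{\partial\epsilon_j}\Big|_{\epsilon=0}=\mu_j^-(z-z_j)\ \hbox{ on }D_i,\ i\neq j.
\end{equation}

\medskip
{\it Step 3: moving the indeterminacies.} We claim that $E_\epsilon$ does not meet $\{\zeta_0\}\times\PP^1$ for almost all small $\epsilon$. We may assume that all $\epsilon_i$ are nonzero. For small $\tau$, the polynomials $\varphi_i$ and $P_i(\widehat G(\zeta_0,\tau),\cdot)$ have no common root. Hence, by (iii), if $(\zeta_0,z)\in E_\epsilon$ with $z\in D_i$, the point $(\alpha(\zeta_0,z,\epsilon),z)$ belongs to
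$$Z_i=\{(\tau,z)\in\BB\times D_i:\ P_i=h_i=0\hbox{ at }(\widehat G(\zeta_0,\tau),z-z_i)\}.$$
By (\ref{proper}), $Z_i$ is finite over a proper analytic subset of $\BB$. It thus has codimension $\geq2$ in $\BB\times D_i$. By (\ref{span}) and (\ref{firstorder}), the map
$$(\epsilon,z)\mapsto(\alpha(\zeta_0,z,\epsilon),z)$$
is a submersion for $\epsilon$ small and $|z-z_i|\leq\rho+1$. There, the inverse image of $Z_i$ has dimension at most $2n-1$, and its projection to the $\epsilon$-space $\C^{2n}$ has measure zero. This proves the claim.

\medskip
{\it Step 4: the sprays.} Fix such an $\epsilon$. By Remmert's theorem, the projection of $E_\epsilon$ to $\Omega$ is a closed analytic subset, which does not contain $\zeta_0$. Choose $\delta\in\OO(\Omega)$ vanishing on it, with $\delta(\zeta_0)=1$. We rescale by $\delta$, as in Gromov's localization lemma \cite[3.5.B]{gromov}, and put
$$\sigma_\epsilon(\zeta,y)=\Phi_\epsilon\Big(\zeta,\frac1{\delta(\zeta)y}\Big).$$
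The point $(\zeta,1/(\delta(\zeta)y))\in\Omega\times\PP^1$ never lies in $E_\epsilon$: either $\delta(\zeta)\neq0$, or its second coordinate is $\infty$. So $\sigma_\epsilon$ is holomorphic on $\Omega\times\C$, and it is a spray over $g$. By (\ref{firstorder}),
$$\partial_y\sigma_\epsilon(\zeta_0,0)=\sum_j\epsilon_jV_j+O(|\epsilon|^2).$$
As $\epsilon$ ranges over a dense subset of a neighborhood of $0$, these vectors span $\C^n$.
\cqfd

\begin{rema}\label{whygeneric}{\rm Over a point $b\notin H^\circ$, a branch of a tooth may degenerate along the whole fiber $\XX_b$. The set $Z_i$ is then a divisor, and the displacement $\alpha$, which is vertical, cannot in general avoid it.}
\end{rema}

We still have to prove Lemma \ref{smoothing}.

\medskip
{\bf Proof of Lemma \ref{smoothing}.} We first construct a formal solution where $h\neq0$. Let $R_h=R[1/h]$, and consider
$$\YY=\{Pu_1=eu_0\}\subset\PP^1_{R_h[[e]]}.$$
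The element $e$ is not a zero divisor on $\YY$. The fiber $\YY_0=\{e=0\}$ is obtained by gluing the section $\{u_1=0\}\cong{\rm Spec}\,R_h$ and $\Sigma\times\PP^1$ along $\Sigma$. Using $u_1/u_0$ as the coordinate on $\PP^1$, the maps $[\gamma]$ and $r$ glue to an $H$-morphism $\psi_0:\YY_0\rightarrow\XX$.

There is an exact sequence
$$0\rightarrow r^*T_\pi(-1)\rightarrow\psi_0^*T_\pi\rightarrow[\gamma]^*T_\pi\rightarrow0.$$
The curves $r_{x,a}$ are free, and $\Sigma$ and ${\rm Spec}\,R_h$ are affine, so $H^1(\YY_0,\psi_0^*T_\pi)=0$. Similarly $H^1(\YY_0,\OO)=0$. By the first vanishing and the smoothness of $\pi$, the morphism $\psi_0$ extends to all infinitesimal neighborhoods of $\YY_0$. By Grothendieck's existence theorem, it extends to an $H$-morphism $\psi:\YY\rightarrow\XX$.

The family $r$ is given by a vector of binary forms of degree $d$, normalized to take the value $\gamma$ at $(1,0)$. Lift it to
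$$\gamma u_0^d+\gamma_1u_0^{d-1}u_1+\cdots+\gamma_du_1^d,\qquad\gamma_j\in R_h^{N+1}.$$
This vector defines $\psi_0$ and an isomorphism $\psi_0^*\OO(1)\cong\OO_{\YY_0}(d)$. The isomorphism extends to $\YY$, since $H^1(\YY_0,\OO)=0$. Every section of $\OO_\YY(d)$ comes from a binary form, since $H^1(\PP^1,\OO(d-1))=0$. Therefore $\psi$ is given by a vector of forms of degree $d$ over $R_h[[e]]$, congruent to the vector above modulo $(e,Pu_1)$.

Evaluating it at $(u_0,u_1)=(P,e)$, we get $\widehat q\in R_h[[e]]^{N+1}$ with
\begin{equation}\label{formal}
\widehat q\equiv P^d\gamma+eP^{d-1}\omega_0\pmod{e^2},\qquad\omega_0\in R_h^{N+1},\quad\omega_0\equiv\gamma_1\pmod P.
\end{equation}
In particular, $\omega_0$ projects to $v$ along $\Sigma$. Over $R_h[[e]][1/e]$, the scheme $\YY$ is the section $[P:e]$. Hence $\widehat q$ satisfies the equations of the cone over $\XX$, and for some integer $M$ and some $\widehat s_j\in R_h[[e]]$ we have
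\begin{equation}\label{unimodular}
\sum_j\widehat q_j\widehat s_j=e^M.
\end{equation}

We now apply Artin approximation for the henselization of the pair $(R_h[e],(e))$, which is a consequence of Popescu's theorem (\cite{popescu}, \cite[Tag 0AH5]{stacks}). It states that a solution in $R_h[[e]]$ of a system of polynomial equations can be approximated to any order by a solution in the henselization. Keeping (\ref{formal}), (\ref{unimodular}) and the equations of the cone, we may thus assume that the $\widehat q_j$ and $\widehat s_j$ come from an \'etale $R_h[e]$-algebra $R'$ with $R'/eR'=R_h$.

Write $R'=R_h[e,t_1,\ldots,t_l]/(A_1,\ldots,A_l)$ with invertible Jacobian, and with $t\equiv0$ modulo $e$. After multiplication by the inverse of the Jacobian matrix at $e=t=0$, the equations read
$$t+ae+\sum_{i+|J|\geq2}a_{iJ}e^it^J=0,\qquad a,\ a_{iJ}\in R_h^l.$$
Express the $\widehat q_j$ and $\widehat s_j$ as polynomials in $(e,t)$ over $R_h$. Let $h^k$ be a common denominator of their coefficients and of $a$, $a_{iJ}$. Substituting $t=h^kt'$, $e=h^{2k}e'$ and dividing by $h^k$, we obtain
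$$t'+h^kae'+\sum_{i+|J|\geq2}h^{k(2i+|J|-1)}a_{iJ}\,e'^i\,t'^J=0.$$
This system has coefficients in $R$. By the implicit function theorem, its formal solution $t'$ is holomorphic near $W\times\C\times\{e'=0\}$ and vanishes for $e'=0$. Thus each $\widehat q_j$ and each $\widehat s_j$ is the sum of its constant term, which lies in $R_h$, and of $e'$ times a holomorphic function on this neighborhood. The constant term of $\widehat q$ is $P^d\gamma$, so $\widehat q$ is holomorphic there.

Finally, choose $\nu>2k$ such that $\omega:=h^\nu\omega_0\in h^{\deg P}R^{N+1}$, and define $q$ by the substitution $e'=\epsilon\varphi h^{\nu-2k}$, that is, $e=\epsilon\varphi h^\nu$. Then (i) and (ii) hold. Where $\epsilon\varphi h\neq0$, we have $q\neq0$ by (\ref{unimodular}). Where $\varphi h=0$, we have $q=P^d\gamma$. This proves (iii).
\cqfd

\section{Special fibers and extension of sections}\label{secspec}

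\subsection{Extension of sections from an analytic subset}

The following result requires nothing of the fibers over $\Delta$. It is a variant of the Oka principle for stratified bundles of \cite{Fstrat}.

\begin{theo}\label{extension} Let $\pi:Y\rightarrow S$ be a holomorphic submersion onto a Stein space, and let $\Delta\subset S$ be a closed analytic subset such that $\pi$ has the Oka property over $S\setminus\Delta$. Let $K$ be a compact $\OO(S)$-convex set, and let $s$ be a continuous section which is holomorphic near $K$ and on $\Delta$. Then $s$ is homotopic to a holomorphic section, through sections equal to $s$ on $\Delta$ and arbitrarily close to $s$ on $K$.
\end{theo}

We use two elementary remarks on homotopies. First, sections which are sufficiently close over a compact set are joined by short geodesics in the fibers, and this homotopy is stationary where the sections agree. The same device patches two homotopies which are close to each other. Second, a homotopy $s_t$ defined near a compact set $L$, with $s_0$ defined on $S$, can be replaced by the global homotopy $s_{t\chi(x)}(x)$, where $\chi$ is a cut-off function equal to $1$ near $L$.

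\begin{lemm}\label{onestep} Let $K\subset L$ be compact $\OO(S)$-convex sets. Let $\delta\in\OO(S)$ vanish on $\Delta$ and satisfy $L\cap\{\delta=0\}\subset K$. Then any continuous section $s$ which is holomorphic near $K$ is homotopic to a continuous section which is holomorphic near $L$. The homotopy can be chosen stationary on $\{\delta=0\}$ and arbitrarily small on $K$.
\end{lemm}
{\bf Proof.} Choose a compact $\OO(S)$-convex neighborhood $K'$ of $K$ near which $s$ is holomorphic. Near $K'$, the bundle $E=s^*T_\pi$ is a direct summand of a trivial bundle with fiber $\C^l$. Composing the projection onto $E$ with the isomorphism of Proposition \ref{local}(a), we obtain a family of holomorphic sections $G(x,\tau)$, $\tau\in\BB\subset\C^l$, defined near $K'$, with $G(\cdot,0)=s$.

Next choose an Oka--Weil neighborhood of $L$. This is an open set $\Omega\Subset S$ containing $L$, with a closed holomorphic embedding $\psi$ into a polydisc $\mathbb D^M$. If $\Omega$ and $\eta>0$ are small enough, we have
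$$\Omega\cap\{|\delta|<3\eta\}\subset{\rm int}\,K'.$$
These choices are now fixed.

Let $\chi$ be a cut-off function equal to $1$ near $K'$ and supported where $G$ is defined. The map $G(x,\chi(x)\tau)$, extended by $s(x)$, is a continuous lift of the projection $S\times\BB\rightarrow S$. We apply the Oka property on the Stein space $\{\delta\neq0\}\times\BB$, with the holomorphically convex compact set
$$\big(K'\cap\{|\delta|\geq\eta/2\}\big)\times{\textstyle\frac12}\overline\BB.$$
We get a holomorphic family of sections $F(x,\tau)$ over $\{\delta\neq0\}$, homotopic to the given one by a homotopy which is arbitrarily small on this compact set.

The implicit function theorem, applied in the directions of $E$, gives an arbitrarily small holomorphic function $c$ with
$$G(x,\tau)=F(x,\tau+c(x,\tau)),\qquad x\in\Omega,\quad \eta/2<|\delta(x)|<3\eta,\quad\tau\in{\textstyle\frac14}\BB.$$
By means of $(\psi,\delta,\tau)$, the domain of $c$ is a closed analytic subset of the Stein manifold
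$$\mathbb D^M\times\{\eta/2<|w|<3\eta\}\times{\textstyle\frac14}\BB.$$
By Cartan's extension theorem and the open mapping theorem, $c$ has a holomorphic extension to this manifold which is arbitrarily small on a given compact subset.

We apply Lemma \ref{split} to this extension, with
$$U_0=\{|w|<2\eta\},\qquad U_1=\{|w|>\eta\},$$
and with parameters in a slightly smaller polydisc containing $\psi(L)$. Here we subtract the constant $(J_0u)(0)$ from $J_0u$ and add it to $J_1u$. This does not affect the proof of that lemma, and it ensures that $\alpha=0$ for $w=0$. Pulling $\alpha$ and $\beta$ back by $(\psi,\delta)$, we obtain a holomorphic section near $L$:
$$s'(x)=G(x,\alpha(x))\ \hbox{ if }|\delta(x)|<2\eta,\qquad s'(x)=F(x,\beta(x))\ \hbox{ if }|\delta(x)|>\eta.$$
It is equal to $s$ where $\delta=0$ and close to $s$ on $K$.

On $\{|\delta|<2\eta\}$, the section $s'$ is joined to $s$ by $G(x,t\alpha(x))$. On $\{|\delta|>\eta\}$, it is joined to $F(\cdot,0)$ by $F(x,t\beta(x))$, and then to $s$ by the homotopy given by the Oka property. Both homotopies stay close to $s$ on the overlap and on $K$. We patch them on the overlap and cut off outside a neighborhood of $L$.
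\cqfd

{\bf Proof of Theorem \ref{extension}.} Let $L\supset K$ be compact and $\OO(S)$-convex. Choose $\delta_1,\ldots,\delta_k\in\OO(S)$ which vanish on $\Delta$ and have no other common zero in $L$. Put
$$K_j=K\cup\big(L\cap\{\delta_{j+1}=\cdots=\delta_k=0\}\big),\qquad0\leq j\leq k.$$
These sets are $\OO(S)$-convex. Indeed, a point $x\in L\setminus K_j$ is separated from $K_j$ by $\delta_iu^\nu$, where $i>j$, $\delta_i(x)\neq0$, $|u(x)|>\sup_K|u|$ and $\nu$ is large. Moreover
$$K_0=K\cup(L\cap\Delta),\qquad K_k=L,\qquad K_j\cap\{\delta_j=0\}\subset K_{j-1}.$$
By Proposition \ref{local}(b) and the remarks on homotopies, we can first deform $s$ to a continuous section which is holomorphic near $K_0$. Applying Lemma \ref{onestep} to the triples $(K_{j-1},K_j,\delta_j)$ in turn, we make it holomorphic near $L$. All these homotopies are stationary on $\Delta$ and arbitrarily small on $K$.

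We repeat this along an exhaustion of $S$ by compact $\OO(S)$-convex sets, with summable errors. The sections and the concatenated homotopies converge uniformly on compact sets, and the limit section is holomorphic.
\cqfd

\subsection{The Oka property for arbitrary families}

{\bf Proof of Theorem \ref{main1}.} By Proposition \ref{criterion}, it suffices to prove (P) over a neighborhood of each point of $B$. The fibers satisfy $H^i(X_b,\OO)=0$ for $i>0$. By the exponential sequence, an ample line bundle on a fiber extends to a neighborhood of this fiber. After shrinking $B$, we thus have an embedding $X\subset B\times\PP^N$. So $f$ is the pullback, by a holomorphic map $B\rightarrow H$, of the universal family over a reduced open subscheme $H$ of a Hilbert scheme, of finite type, parameterizing smooth rationally connected subvarieties of $\PP^N$. By Theorem \ref{generic} and Noetherian induction, there are closed subsets
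$$H=H_0\supset H_1\supset\cdots\supset H_l=\emptyset$$
such that the universal family has the Oka property over each $H_i\setminus H_{i+1}$.

Let $\Omega\subset\C^m$ be a convex open set, $g:\Omega\rightarrow X$ a holomorphic map, and $\zeta_0\in\Omega$. Let $r$ be a rational curve in the fiber of $f$ through $g(\zeta_0)$, with $r(0)=g(\zeta_0)$. Consider
$$S=\Omega\times\C,\qquad S'=(\Omega\times\{0\})\cup(\{\zeta_0\}\times\C),$$
and let $Y\rightarrow S$ be the pullback of $f$ by $(\zeta,y)\mapsto f(g(\zeta))$. The maps $g$ and $r$ define a holomorphic section of $Y$ over $S'$. The bundle $Y\rightarrow S$ is topologically trivial by Ehresmann's theorem, and $S'$ is a retract of $S$. So this section extends to a continuous section $s$ over $S$.

Let $S_i$ be the union of $S'$ and of the inverse image of $H_i$ in $S$. Then $S_l=S'$, $S_0=S$, and $Y$ has the Oka property over $S_i\setminus S_{i+1}$. Suppose that $s$ is holomorphic on $S_{i+1}$. Theorem \ref{extension}, applied to the Stein space $S_i$, deforms $s_{\mid S_i}$ to a holomorphic section without changing it on $S_{i+1}$. This homotopy extends to $S$, because the pair $(S,S_i)$ can be triangulated and $Y$ is topologically trivial.

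By descending induction on $i$, we obtain a holomorphic section over $S$ with the prescribed values on $S'$. It is a spray $\sigma$ over $g$ with $\sigma(\zeta_0,y)=r(y)$. The vectors $r'(0)$ span the tangent space of the fiber, as we saw in Lemma \ref{teeth}. Hence (P) holds and $f$ has the Oka property. The statement on spaces of sections is the parametric Oka property applied to $p={\rm Id}_B$.
\cqfd

{\bf Proof of Theorem \ref{main2}.} By Theorem \ref{main1}, the submersion $X^\circ\rightarrow S$ has the Oka property over $S\setminus\Delta$. We conclude by Theorem \ref{extension}.
\cqfd

\subsection{Application: existence of sections}

{\bf Proof of Corollary \ref{existence}.} By Theorem \ref{main2}, we only have to construct continuous sections. Recall that rationally connected projective manifolds are simply connected (see \cite[Corollary 4.18]{debarre}).

(i) The map $f$ is a topological fiber bundle. It is trivial if $S$ is contractible. If $\dim S\leq2$, then $S$ has the homotopy type of a CW complex of dimension $\leq2$, by Andreotti--Frankel. A bundle with simply connected fibers over such a complex has a section.

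(ii) By Proposition \ref{local}(b), the given section extends to a section of $X^\circ$ over a neighborhood of $\Delta$. Triangulate the pair $(S,\Delta)$, and choose a closed regular neighborhood $T$ of $\Delta$ inside this neighborhood. Let $j:S\setminus\Delta\rightarrow S$ be the inclusion, and let $\mathcal L_i$ be the local system on $S\setminus\Delta$ of the $i$-th homotopy groups of the fibers. The obstructions to extending the section from $T$ to $S$ lie in the groups
$$H^{i+1}(S\setminus{\rm int}\,T,\partial T;\mathcal L_i)=H^{i+1}(S,j_!\mathcal L_i),\qquad i\geq2.$$
A complex constructible sheaf on a Stein manifold has no cohomology in degrees greater than the complex dimension \cite[Theorem 10.3.8]{KS}. So these groups vanish.
\cqfd

\end{document}
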